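\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\tb}{\tilde{b}}

\title{Harmonic measure on singular Yamabe spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Poisson operator of the singular Yamabe metric at $s=n$ attaches a conformally invariant harmonic measure to a domain in $S^{n+1}$. For $n=1$ this is classical harmonic measure. We prove that the theorem of Makarov, Jones and Wolff, which is false for the Laplacian in higher dimensions, holds for this measure in every dimension: if the singular Yamabe function vanishes at the boundary, however rough, then the measure is carried by a set of $\sigma$-finite $n$-dimensional Hausdorff measure. For $n=2$ we assume a thickness condition, which holds whenever the complement is a nondegenerate continuum. In contrast with the plane, we also obtain a uniform power estimate for the Poisson kernel, and a strict drop in dimension for every cocompact Kleinian domain of negative Yamabe type other than the ball.
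\end{abstract}
\maketitle

\section{Introduction}

Chang, McKeown and Yang \cite{cmy} proposed to study the conformal geometry of a manifold with boundary through the global scattering theory of its singular Yamabe metric. For a plane domain this metric is the Poincar\'e metric, and the global theory includes that of harmonic measure. Its central theorem says that harmonic measure lives on a one-dimensional set, however large the boundary may be. In this paper we show that singular Yamabe scattering carries that theorem to all dimensions.

Let $(X^{n+1},\bar g)$ be compact with smooth boundary. There is a unique defining function $u$ such that $g=u^{-2}\bar g$ has scalar curvature $-n(n+1)$ \cite{ln74,am88,acf92}. The Poisson operator $\cP(s)$ of \cite{gz03,cmy} sends boundary data $f$ to the solution of
\[
(\Delta_g+s(n-s))v=0,\qquad v\sim u^{n-s}f .
\]
Two values of $s$ stand out. At $s=\frac{n+1}{2}$, on a Euclidean domain, $u^{s-n}\cP(s)f$ is the classical harmonic extension of $f$. At $s=n$, the value from which \cite{cmy} obtains the extrinsic $Q$-curvature and the renormalized volume, $\cP(n)f$ is the $g$-harmonic extension of $f$. This is the only member of the family which acts on functions in a conformally invariant way. The two values coincide exactly when $n=1$.

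Now let $\Omega\subset S^{n+1}$ be an arbitrary domain. Exhaust it by smooth domains, and let $u$ be the increasing limit of their singular Yamabe functions. We call $\Omega$ \emph{regular} if $u$ is finite and tends to zero at $\partial\Omega$, and \emph{thick} if moreover $u\le A\dist(\cdot,\partial\Omega)$ near $\partial\Omega$ for some $A$. Lipschitz and NTA domains are thick, and so is every domain in $S^3$ whose complement is connected and has more than one point (Lemma \ref{thick}). On a regular domain each $f\in C(\partial\Omega)$ has a unique $g$-harmonic extension (Lemma \ref{dirichlet}), which we write as
\[
\cP(n)f(x)=\int_{\partial\Omega}f\,d\omega^x .
\]
We call $\omega^x$ the \emph{singular Yamabe harmonic measure}. It is M\"obius invariant. By Harnack's inequality, measures with different poles are comparable, so we fix a pole and write $\omega$. As usual, $\dim\omega$ is the least Hausdorff dimension of a Borel set of full measure.

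The case $n=1$ is well understood. Makarov \cite{mak85} proved that $\dim\omega=1$ for simply connected domains. Jones and Wolff \cite{jw88} proved that $\dim\omega\le1$ for all domains, and Wolff \cite{w93} that $\omega$ is carried by a set of $\sigma$-finite length. For classical harmonic measure in $\R^{n+1}$, Bourgain \cite{b87} bounded the dimension away from $n+1$, but Wolff \cite{w95} showed that it can exceed $n$; see also \cite{lvv05}. So the planar theorem fails along the branch $s=\frac{n+1}{2}$. Our main result is that it holds along the branch $s=n$. From now on $n\ge2$.

\begin{mainthm}\label{A}
Let $\Omega\subset S^{n+1}$ be a regular domain. If $n=2$, assume that $\Omega$ is thick. Then there are $\eps,C>0$ such that for every $L>0$ there is a Borel set $F\subset\partial\Omega$ with
\[
\cH^n(F)\le L,\qquad \omega(\partial\Omega\setminus F)\le CL^{-\eps}.
\]
In particular, $\omega$ is carried by a set of $\sigma$-finite $\cH^n$ measure, and
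\[
\dim\omega\le n .
\]
If $n\ge3$, then $\eps$ depends only on $n$.
\end{mainthm}

The bound $n$ is attained by every smooth domain. Behind Theorem \ref{A} is an estimate for the kernel of $\cP(n)$ on smooth domains which is independent of the area, curvature and topology of the boundary.

\begin{mainthm}\label{B}
Let $K$ be a smoothly bounded compact subset of the unit ball of $\R^{n+1}$ which contains a ball of radius $\rho$, and suppose that $\Omega=S^{n+1}\setminus K$ is connected. If $n=2$, assume that $K$ is connected. Write $d\omega^\infty=k\,dS$, where $dS$ is Euclidean area. Then
\[
\oint_{\partial\Omega}k^{1-\eps}\,dS\le C,
\]
where $\eps>0$ and $C$ depend only on $n$ and $\rho$.
\end{mainthm}

No such estimate holds in the plane. There the integral equals $\int|f'|^{\eps}$ for the Riemann map $f$, and it is unbounded over approximations to suitable snowflakes \cite[Chapter VIII]{gm05}. In higher dimensions the bending of the boundary concentrates $\omega$ by a definite amount, and this also gives the next result. Given $x_j\to\partial\Omega$, translate $x_j$ to the origin and dilate so that its distance to the boundary is one. Pass to a subsequence along which the complements converge locally in the Hausdorff sense. We call the component containing the origin of the complement of the limit a \emph{blow-up} of $\Omega$.

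\begin{mainthm}\label{C}
If $\Omega$ is thick and no blow-up of $\Omega$ is a half-space, then $\dim\omega<n$.
\end{mainthm}

The proof yields a rigidity theorem for conformally flat manifolds.

\begin{maincor}\label{D}
Let a group $\Gamma$ of M\"obius transformations act freely, properly discontinuously and cocompactly on a domain $\Omega\subset S^{n+1}$, and suppose that $\Omega/\Gamma$ has negative Yamabe constant. Then $\Omega$ is thick, $g$ is the lift of the Yamabe metric, and $\dim\omega\le n$, with equality if and only if $\Omega$ is a round ball.
\end{maincor}

For $n=1$, by contrast, Makarov's theorem gives equality for every quasi-Fuchsian group. Finally, flatness of the background is not needed. The definitions of $u$, of regularity and of $\omega$ make sense in any Riemannian manifold.

\begin{mainthm}\label{E}
If $n\ge3$, the conclusions of Theorem \ref{A} hold for every regular domain in a closed Riemannian manifold of dimension $n+1$.
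\end{mainthm}

Several comments are in order. The closest earlier results known to us are nonlinear. Lewis, Nystr\"om and Vogel \cite{lnv13} and Akman, Lewis and Vogel \cite{alv17} proved $\sigma$-finiteness for $p$-harmonic measure with $p\ge n+1$. As in \cite{jw88}, they use the fact that the logarithm of the gradient is a subsolution. This fails for linear equations when $n\ge2$, and its failure is what Wolff's examples exploit. Our operator is $\dv(u^{1-n}\nabla)$. Operators weighted by a regularized distance are studied in \cite{dfm21}, and \cite{dm21} shows how strongly elliptic measure can depend on the coefficients. A dimension drop for classical harmonic measure on non-flat Ahlfors regular boundaries is proved in \cite{az20}.

The idea of bounding the dimension through the entropy of the Poisson kernel goes back to Carleson and to \cite{jw88}. We also use the refined Kato inequality of Stein and Weiss \cite{sw60}. The new ingredient is the differential inequality of Theorem \ref{local}. It couples the Green's function to the singular Yamabe equation, in such a way that the wrong sign in the Bochner formula is outweighed by a sum of squares.

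We do not know whether thickness can be dropped when $n=2$. It is used because one quadratic form below is positive only for $n\ge3$.

The paper is organized as follows. Section \ref{back} contains background, and reduces dimension bounds to an estimate on the level sets of the Green's function. In section \ref{loc} we prove the differential inequality for $n\ge3$. In section \ref{glob} we integrate it and prove the results above. Section \ref{comp} contains the additional computation needed for $n=2$. The potential-theoretic lemmas are proved in appendix \ref{app}.

\section{Background}\label{back}

\subsection{The singular Yamabe metric}
Set
\[
\sigma=\frac{n+1}{2},\qquad \nu=\frac{n-1}{2},\qquad p=\frac{n+3}{n-1},
\]
so that $\sigma-\nu=1$ and $\sigma+\nu=n$. After a M\"obius transformation, the pole of $\omega$ is $\infty$ and $K=S^{n+1}\setminus\Omega$ lies in the open unit ball. We use the Euclidean metric as background and write $\delta(x)=\dist(x,K)$. The singular Yamabe equation is
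\begin{equation}\label{sy}
u\Delta u=\sigma(|\nabla u|^2-1).
\end{equation}
In terms of $\psi=u^{-\nu}$ and $V=\sigma\nu u^{-2}$, it reads $\Delta\psi=V\psi=\sigma\nu\psi^p$.

We use the following standard facts \cite{ln74}. The function $u$ increases with the domain. If $u$ is finite, then it is real-analytic, the functions $u_j$ of any smooth exhaustion $\Omega_j$ converge to it locally smoothly, and $g$ extends smoothly over $\infty$. For the interior and the exterior of the sphere $|x-x_0|=R$, we have $u=\big|R^2-|x-x_0|^2\big|/2R$. In particular $u\ge\delta/2$ always. On a thick domain we may therefore assume that
\begin{equation}\label{thickeq}
\delta/2\le u\le A\delta\qquad\text{for }|x|\le4 .
\end{equation}

\begin{lemma}\label{thick}
Suppose that $\delta(x)=1$ and that $K\cap B(x,3)$ carries a probability measure $\mu$ with $\mu(B(z,r))\le C_0r^\alpha$ for all $z,r$, where $\alpha>\nu$. Then $u(x)\le C(n,\alpha,C_0)$.
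\end{lemma}

A continuum of diameter $d$ has one-dimensional Hausdorff content at least a constant times $r$ in each ball of radius $r\le d$ centered on it. So by Frostman's lemma and scaling, when $n=2$,
\begin{equation}\label{cont}
u(x)\le C\delta(x)\ \text{ if a component of $K$ nearest to $x$ has diameter at least $\delta(x)$.}
\end{equation}
More generally, $u(x)/\delta(x)$ is bounded in terms of the ratio of $\delta(x)$ to that diameter.

\subsection{The Poisson operator and the Green's function}
The Laplacian of $g$ is
\[
\Delta_gf=u^{n+1}\dv(u^{1-n}\nabla f)=u^2\psi^{-1}(\Delta-V)(\psi f).
\]

\begin{lemma}\label{dirichlet}
Let $\Omega$ be regular. Every $f\in C(\partial\Omega)$ has a unique $g$-harmonic extension in $C(\overline\Omega)$. If $E\subset\partial\Omega\setminus B(x,R)$ is a Borel set and $f_E(z)=\psi(z)\omega^z(E)$, extended by zero to $K$, then
\begin{equation}\label{ko}
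f_E(z)\le\Big(\frac{2R}{R^2-|z-x|^2}\Big)^{\nu}\ \text{ on }B(x,R),\qquad
f_E(x)\le\frac{1}{|B(x,R/2)|}\int_{B(x,R/2)}f_E .
\end{equation}
\end{lemma}

The Green's function of $g$ is $G(x,z)=G_V(x,z)/\psi(x)\psi(z)$, where $G_V\le C|x-z|^{1-n}$ is the minimal Green's function of $V-\Delta$ on $\Omega$. We put
\[
G=G(\cdot,\infty),\qquad \phi=\psi G,\qquad h=\frac{G}{u^n}=\frac{\phi}{u^{\sigma}} .
\]
Then $\Delta\phi=V\phi$. Since $|z|^{n-1}\psi(z)$ has a positive limit at infinity, $\phi$ is bounded. Hence $G$ tends to zero at the boundary of a regular domain. Along an exhaustion the domains increase and the potentials $V_j$ decrease, so $G_{V_j}$ increases to $G_V$. Thus $G_j\to G$ locally smoothly.

For a regular value $t$ of $G$, Green's formula shows that
\[
d\mu_t=u^{1-n}|\nabla G|\,dS\quad\text{on }\{G=t\}
\]
is a probability measure, and that $f(\infty)=\int f\,d\mu_t$ for every $g$-harmonic $f$.

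Suppose that $\partial\Omega$ is smooth, with inward normal $\mathbf n$. Then $u$ is polyhomogeneous, with $u=\delta+O(\delta^2)$ \cite{acf92}. By \cite{mm87,maz91}, as adapted to such metrics in \cite[Appendix A]{cmy}, $h$ is polyhomogeneous and continuous up to the boundary. Its boundary values are positive by the Hopf lemma. We need only the consequences that, at $\partial\Omega$,
\begin{equation}\label{bdry}
\nabla u\to\mathbf n,\qquad u\nabla^2u\to0,\qquad u\nabla h\to0,\qquad u^2\nabla^2h\to0,\qquad k=nh .
\end{equation}
So $h$ is an interior substitute for the Poisson kernel. The next result makes this precise on any regular domain.

\begin{proposition}\label{density}
Let $\Omega$ be regular, $n-\frac12\le\alpha\le n$ and $0<\eps\le\nu/\sigma$. Set
\[
I=\liminf_{t\to0}\int\big(u^{\alpha-n}/h\big)^{\eps}\,d\mu_t .
\]
For each $\tau>0$ there is a Borel set $F_\tau\subset\partial\Omega$ with $\cH^\alpha(F_\tau)\le C/\tau$ and $\omega(\partial\Omega\setminus F_\tau)\le C\tau^\eps I$. In particular, $\dim\omega\le\alpha$ if $I<\infty$.
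\end{proposition}

These three statements are proved in appendix \ref{app}.

\subsection{Notation}
Unmarked derivatives and inner products are Euclidean, and $c,C$ are positive constants. We use the scale-invariant vector fields
\[
b=\nabla u,\qquad y=u\nabla\log\phi,\qquad a=u\nabla\log G=y+\nu b,\qquad q=u\nabla\log h=y-\sigma b,
\]
together with
\[
\eta=|y|,\qquad e=y/\eta,\qquad \beta=b\cdot e,\qquad P=u\nabla\eta,\qquad H=u^2\nabla^2\phi/\phi .
\]
Since $\Delta\phi>0$, the set $\{\eta=0\}$ has measure zero. For a half-space with its pole at infinity we have $\phi=u^\sigma$, so that $y=\sigma e$, $b=e$ and $He=(\tr H)e$. We measure the deviation from this model by
\[
\ty=y-\sigma e,\qquad \tb=b-e,\qquad T=\frac{He-(\tr H)e}{\eta},
\]
and we set
\[
\Theta=|\ty|^2+|\tb|^2,\qquad \cD=\eta|T|^2+(1+\eta)\Theta .
\]
Note that $q=\ty-\sigma\tb$ and $a=ne+\ty+\nu\tb$. Finally, for a vector field $Z$ we put
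\[
\Dv Z=u\dv Z+q\cdot Z=\frac uh\dv(hZ).
\]

\section{Local analysis}\label{loc}

In this section $u$ is any positive solution of \eqref{sy} on an open set, and $\phi$ is any positive solution of $\Delta\phi=V\phi$. Inequalities between divergences hold in the sense of distributions. The main result is the following.

\begin{theorem}\label{local}
Suppose that $n\ge3$, or that $n=2$ and $\eta\le\Lambda$. There is a vector field
\begin{equation}\label{form}
Z=f_0(\eta)P+f_1(\eta)y+f_2(\eta)b,\qquad \sigma f_1(\sigma)+f_2(\sigma)=0,
\end{equation}
with Lipschitz functions $f_i$, such that
\begin{equation}\label{key}
\Dv Z\ge a\cdot q+c\,\cD,\qquad |Z|^2\le C(1+\eta)\cD .
\end{equation}
Consequently, for some $\eps\in(0,\nu/\sigma]$ the vector field $W=h^{1-\eps}(a+\eps Z)$ satisfies
\begin{equation}\label{divW}
\dv W\ge c\,\cD\,h^{1-\eps}/u .
\end{equation}
The functions $f_i$ and all constants depend only on $n$, and on $\Lambda$ if $n=2$.
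\end{theorem}

We begin with the first-order identities. Since $ha=u^{1-n}\nabla G$ is divergence free, \eqref{sy} gives
\begin{equation}\label{first}
\Dv a=0,\qquad \Dv b=\eta\beta-\sigma,\qquad \Dv y=-\nu(\eta\beta-\sigma).
\end{equation}
Also $\Dv(f(\eta)Z)=f(\eta)\Dv Z+f'(\eta)P\cdot Z$, and
\begin{equation}\label{aq}
a\cdot q=\eta^2-\eta\beta-\sigma\nu|b|^2 .
\end{equation}
Differentiating $\eta=u|\nabla\phi|/\phi$ and using $\tr H=\sigma\nu$, we find
\begin{equation}\label{P}
P=He+\eta(b-y)=\eta(T+b-y)+\sigma\nu e=\eta(T+\tb-\ty)-\nu\ty .
\end{equation}

\begin{lemma}\label{bochner}
We have
\[
\Dv P\ge\frac\eta n|T|^2+P\cdot\big((2-\nu)b-y\big)+\eta\big(2\eta\beta+(\nu-1)|b|^2-\sigma\big)-2\sigma\nu\beta .
\]
\end{lemma}

\begin{proof}
The function $\eta$ is the norm of a smooth vector field, so it is locally semiconvex. Hence $\Dv P$ is a measure with nonnegative singular part, and it suffices to compute where $\eta>0$. Bochner's formula and $\Delta\phi=V\phi$ give
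\[
u^2\frac{\Delta|\nabla\phi|}{|\nabla\phi|}=\frac{|H|^2-|He|^2}{\eta^2}+\sigma\nu-\frac{2\sigma\nu\beta}{\eta}.
\]
By \eqref{sy},
\[
u\nabla\log\frac u\phi=b-y,\qquad u^2\Delta\log\frac u\phi=\nu|b|^2-\sigma-\sigma\nu+\eta^2 .
\]
Apply the product rule to $\eta=|\nabla\phi|\cdot(u/\phi)$, and substitute $He=P-\eta(b-y)$ in the cross term. This gives
\[
u^2\Delta\eta=\frac{|H|^2-|He|^2}{\eta}+2P\cdot(b-y)+\eta\big(2\eta\beta+(\nu-1)|b|^2-\sigma\big)-2\sigma\nu\beta .
\]
Now $\Dv P=u^2\Delta\eta+(y-\nu b)\cdot P$. Finally, split $H$ according to $\R e\oplus e^\perp$ and apply the Cauchy--Schwarz inequality to the trace over $e^\perp$. We get
\[
|H|^2-|He|^2\ge|H_{e\perp}|^2+\tfrac1n(\tr H-H_{ee})^2\ge\tfrac1n\eta^2|T|^2 .\qedhere
\]
\end{proof}

We next add first-order terms so as to complete squares. Set
\[
Y=P+\frac{n-1}{n}\,\eta y+\Big(\frac\sigma n+\nu-2\Big)\eta b,\qquad Z_0=\frac n\sigma(Y-2\nu b)+\lambda a .
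\]
The constant $\lambda$ is chosen so that $Z_0$ satisfies the normalization in \eqref{form}; it does not affect $\Dv Z_0$. Define the quadratic forms
\begin{align*}
Q_1(y,b)&=3|y|^2+(6\sigma-8)\,y\cdot b+(7\sigma^2-16\sigma+8)|b|^2,\\
Q_2(y,b)&=2|y|^2+(\sigma-2)\,y\cdot b+\sigma^2|b|^2 .
\end{align*}

\begin{lemma}\label{squares}
For every $n\ge2$,
\begin{equation}\label{sos}
\Dv Z_0-a\cdot q\ge\frac{\eta}{4\sigma}\Big(|2T-q|^2+Q_1(\ty,\tb)\Big)+\frac\nu\sigma\,Q_2(\ty,\tb).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{bochner} and \eqref{first},
\[
\Dv Y\ge\frac\eta n|T|^2-\frac1nP\cdot q+\eta\big(\eta\beta+(\nu-1)|b|^2\big)-2\sigma\nu\beta .
\]
Substitute $P=\eta(T+b-y)+\sigma\nu e$. Since $n=2\sigma-1$, we have
\[
-|q|^2+4(y-b)\cdot q+4n\,y\cdot b+4n(\nu-1)|b|^2=Q_1(y,b),
\]
and therefore
\[
\frac n\sigma\Dv Y\ge\frac{\eta}{4\sigma}\Big(|2T-q|^2+Q_1(y,b)\Big)-\nu\eta-\nu(3\sigma-2)\beta .
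\]
Expanding about $(y,b)=(\sigma e,e)$,
\[
Q_1(y,b)=Q_1(\ty,\tb)+4\big((3\sigma-2)\eta+(5\sigma^2-10\sigma+4)\beta-2n\nu\big).
\]
Now add $-\frac{2n\nu}{\sigma}(\eta\beta-\sigma)$ and subtract \eqref{aq}. Apart from the first term on the right of \eqref{sos}, what remains is
\[
\frac\nu\sigma\Big(2\eta^2+(\sigma-2)\eta\beta+\sigma^2|b|^2-(5\sigma-2)\eta-\sigma(3\sigma-2)\beta+\sigma(4\sigma-2)\Big).
\]
The expression in parentheses is $Q_2(\ty,\tb)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Let $n\ge3$, so that $\sigma\ge2$. The form $Q_2$ is positive definite. So is $Q_1$, because
\[
3(7\sigma^2-16\sigma+8)-(3\sigma-4)^2=4(3\sigma^2-6\sigma+2)>0 .
\]
Since $|q|^2\le C\Theta$, the right side of \eqref{sos} is at least $c\,\cD$, and we take $Z=Z_0$. The field $Z$ for $n=2$ is constructed in section \ref{comp}.

In both cases $f_0$ is bounded and $f_1,f_2$ are Lipschitz. Write
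\[
f_1y+f_2b=f_1\ty+f_2\tb+(\sigma f_1+f_2)e .
\]
The normalization in \eqref{form} gives $|\sigma f_1+f_2|\le C|\ty|$. Together with \eqref{P}, this yields $|Z|\le C\big(\eta|T|+(1+\eta)\Theta^{1/2}\big)$, and the second inequality in \eqref{key} follows.

As $(1+\eta)|q|^2\le C\cD$, we also have $|q\cdot Z|\le C\cD$. Hence
\[
\frac{u}{h^{1-\eps}}\dv W=\eps(\Dv Z-a\cdot q)-\eps^2q\cdot Z\ge\eps(c-C\eps)\cD ,
\]
which is \eqref{divW} for small $\eps$.
\end{proof}

\section{Global analysis}\label{glob}

We fix $\eps$ as in Theorem \ref{local} and put
\[
dm=h^{1-\eps}u^{-1}dx .
\]
We also fix a smooth function $0\le\chi_0\le1$ which equals $1$ for $|x|\le2$ and $0$ for $|x|\ge3$. If \eqref{thickeq} holds, then $V\le C\delta(x)^{-2}$ on $B(x,\delta(x)/2)$. Harnack's inequality and interior estimates then show that
\begin{equation}\label{bounded}
\eta+|b|+|P|\le C(n,A)\qquad\text{for }|x|\le3 .
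\end{equation}
This supplies the bound $\Lambda$ needed when $n=2$.

\begin{proposition}\label{smooth}
Let $\partial\Omega$ be smooth, and assume \eqref{thickeq} if $n=2$. Let $M=\int|W|\,|\nabla\chi_0|\,dx$. Then
\begin{equation}\label{total}
\oint_{\partial\Omega}h^{1-\eps}\,dS+\int\chi_0\cD\,dm\le CM .
\end{equation}
Moreover, if $G>e^{\ell+1}$ for $|x|\ge2$, then
\begin{equation}\label{shell}
\int_{\ell<\log G<\ell+1}|a|^2\,dm\le CM .
\end{equation}
Here $C$ depends only on $n$, and on $A$ if $n=2$.
\end{proposition}

\begin{proof}
By \eqref{bdry}, at the boundary we have $b\to\mathbf n$, $y\to\sigma\mathbf n$ and $P\to0$. So $Z\to0$ by \eqref{form}, and $W\to nh^{1-\eps}\mathbf n$. Let $\chi$ be a Lipschitz function with $0\le\chi\le\chi_0$ which equals $1$ near $\partial\Omega$. The divergence theorem gives
\begin{equation}\label{parts}
n\oint_{\partial\Omega}h^{1-\eps}\,dS+\int\chi\dv W=-\int W\cdot\nabla\chi\,dx ,
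\end{equation}
where $\dv W$ is a nonnegative measure. Taking $\chi=\chi_0$ and using \eqref{divW} proves \eqref{total}. It also shows that the left side of \eqref{parts} is at most $M$ for every such $\chi$.

Now take $\chi=\min\{1,(\ell+1-\log G)_+\}$. We obtain
\[
\int_{\ell<\log G<\ell+1}\big(|a|^2+\eps\,a\cdot Z\big)\,dm\le M .
\]
Where $\Theta\le1$, the function $\eta$ is bounded, so $|Z|^2\le C\cD$. Where $\Theta\ge1$, we have $|a|\le C\Theta^{1/2}$, so $|a||Z|\le C\cD$. In both cases $\eps|a||Z|\le\frac12|a|^2+C\cD$, and \eqref{shell} follows from \eqref{total}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If $n=2$, then \eqref{thickeq} holds with $A=A(\rho)$, by \eqref{cont} and the sentence following it. By \eqref{bdry} and \eqref{total}, it remains to bound $M$ in terms of $n$ and $\rho$.

Compare $\Omega$ with the exteriors of the unit ball and of the ball of radius $\rho$. This bounds $u$ above and below on $\frac32\le|x|\le4$, and likewise $\lim_{z\to\infty}|z|^{n-1}\psi(z)$. Moreover, $G_V$ lies between the Newtonian kernel and the corresponding Green's function for the exterior of the unit ball. So $\phi$ is also bounded above and below on that annulus. Interior estimates now bound $W$ on the support of $\nabla\chi_0$.
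\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose a smooth exhaustion $\Omega_j$. If $n=2$, we choose it so that \eqref{thickeq} holds uniformly, as follows. Let $K_j$ be a smooth compact set lying between the $4^{-j}$- and the $2\cdot4^{-j}$-neighborhoods of $K$, each of whose components meets $K$. Let $\Omega_j$ be the component of its complement containing $\infty$, and let $\delta_j=\dist(\cdot,K_j)$. Where $\delta_j\le4^{-j}$, we have $u_j\le C\delta_j$ by \eqref{cont}. Elsewhere in $|x|\le4$, we have $u_j\le u\le A\delta\le3A\delta_j$.

Since $u_j\to u$ and $G_j\to G$ locally smoothly, the numbers $M_j$ are bounded. By the maximum principle, the $G_j$ have a common positive lower bound on $|x|\ge2$. Proposition \ref{smooth} and Fatou's lemma therefore give, on $\Omega$ itself,
\begin{equation}\label{limit}
\int\chi_0\Theta\,dm\le C,\qquad \int_{\ell<\log G<\ell+1}|a|^2\,dm\le C\quad\text{for all }\ell\le\ell_0 .
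\end{equation}
By the coarea formula, for any Borel function $f\ge0$,
\begin{equation}\label{coarea}
\int f\,|a|^2\,dm=\int_0^\infty\Big(\int fh^{-\eps}\,d\mu_t\Big)\frac{dt}{t}.
\end{equation}
Hence $\liminf_{t\to0}\int h^{-\eps}d\mu_t<\infty$. Now apply Proposition \ref{density} with $\alpha=n$ and $\tau=C/L$.
\end{proof}

The first estimate in \eqref{limit} has not yet been used. It gives the drop in dimension.

\begin{proposition}\label{drop}
Let $\Omega$ be thick. Suppose there are $c_0,\delta_0>0$ such that the mean of $(|\nabla u|-1)^2$ over $B(x,\delta(x)/2)$ is at least $c_0$ whenever $\delta(x)<\delta_0$. Then $\dim\omega<n$.
\end{proposition}

\begin{proof}
We may assume that $\delta_0<\frac12$. For $0\le\gamma\le1$ and $N\ge1$, let $w=\min\{u^{-\gamma},N\}$. On each of the balls above, $u$, $h$ and $w$ are comparable to constants, uniformly in $\gamma$ and $N$. Since $\Theta\ge(|\nabla u|-1)^2$, the Besicovitch covering theorem gives
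\begin{equation}\label{cover}
\int\chi_0w\,dm\le C+C\int\chi_0w\,\Theta\,dm .
\end{equation}
With $\gamma=0$, this and \eqref{limit} show that $\int\chi_0\,dm<\infty$.

By \eqref{bounded}, $|W|\le Ch^{1-\eps}$ and $u|\nabla w|\le C\gamma w$ on the support of $\chi_0$. Test \eqref{divW} against $\chi_0w\,\zeta(u/t)$, where $\zeta$ vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The term containing $\zeta'$ is at most $CN\,m(\{t<u<2t\})$, which tends to zero with $t$. Thus
\[
\int\chi_0w\,\Theta\,dm\le C+C\gamma\int\chi_0w\,dm .
\]
For small $\gamma>0$, the last term can be absorbed in \eqref{cover}. Letting $N\to\infty$, we get $\int\chi_0u^{-\gamma}dm<\infty$. We may assume that $\gamma\le\eps/2$. Since $a$ is bounded, \eqref{coarea} shows that $\liminf_{t\to0}\int u^{-\gamma}h^{-\eps}d\mu_t=0$. Proposition \ref{density} now applies with $\alpha=n-\gamma/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
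Suppose that the hypothesis of Proposition \ref{drop} fails along a sequence $x_j\to\partial\Omega$. By \eqref{thickeq}, a subsequence of the rescaled functions $\delta(x_j)^{-1}u(x_j+\delta(x_j)\,\cdot\,)$ converges smoothly on compact subsets of a blow-up $\Omega_\infty$. The limit $u_\infty$ solves \eqref{sy} and is comparable to the distance to $\partial\Omega_\infty$.

On a ball we have $|\nabla u_\infty|=1$, and hence $\Delta u_\infty=0$ by \eqref{sy}. Bochner's formula gives $\nabla^2u_\infty=0$ there. By analyticity $u_\infty$ is affine on $\Omega_\infty$. As it vanishes on $\partial\Omega_\infty$, the blow-up is the half-space $\{u_\infty>0\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The lift of the Yamabe metric of scalar curvature $-n(n+1)$ gives a solution of \eqref{sy}, which bounds every $u_j$ from above. So $u$ is finite, and $K$ has at least two points. The metric $g$ is $\Gamma$-invariant, so it is that lift, by uniqueness on the closed manifold $\Omega/\Gamma$.

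By cocompactness and M\"obius invariance, every $x\in\Omega$ lies in a round ball $B\subset\Omega$ whose singular Yamabe function satisfies $u(x)\le Cu_B(x)$. For distinct $\xi_1,\xi_2\in K$ we have
\[
u_B(x)\le\frac{|x-\xi_1|\,|x-\xi_2|}{|\xi_1-\xi_2|}.
\]
Indeed this inequality is M\"obius invariant, and it is clear when $\xi_2=\infty$. Taking $\xi_1$ nearest to $x$, and $|\xi_1-\xi_2|\ge\frac12\operatorname{diam}K$, we see that $\Omega$ is thick.

If $\dim\omega<n$ fails, the preceding proof produces a sequence of $g$-balls of fixed radius on which the curvature of $g$ tends to $-1$. By cocompactness, $g$ is hyperbolic on an open set. There the trace-free Hessian of $u$ vanishes, so by analyticity $u$ is a quadratic polynomial $c_2|x|^2+c_1\cdot x+c_0$ on $\Omega$. Equation \eqref{sy} gives $|c_1|^2-4c_0c_2=1$, so the zero set of this polynomial is a sphere. Since $u$ vanishes on $\partial\Omega$, the domain is a round ball. Conversely, $\dim\omega=n$ for a ball.
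\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Derivatives now refer to the background metric $\bar g$, and $J$ is its scalar curvature divided by $2n$. Equation \eqref{sy} acquires the term $-Ju^2$ on the right, and $\psi$ and $\phi$ solve $\Delta f=(V+\nu J)f$. The changes to section \ref{back} are given in appendix \ref{curved}. We check that Theorem \ref{local} survives where $u$ is small.

We still have $\Dv a=0$. The other two identities in \eqref{first}, the identity $\tr H=\sigma\nu$, and the last two expressions in \eqref{P} acquire errors $O(u^2)$. The formula for $u^2\Delta\eta$ acquires an error $O(u^2\eta+u^3)$, coming from the Ricci tensor, $J$ and $\nabla J$. Since $1+\eta+|q|\le C(1+\Theta)$, for $u\le1$ we obtain
\[
\Dv Z_0\ge a\cdot q+c\,\cD-Cu^2(1+\cD).
\]
On the other hand,
\[
\Dv(ua)=u\,a\cdot b\ge u\big(n-C\Theta^{1/2}-C\Theta\big)\ge u(1-C\Theta).
\]
Hence there is $u_0>0$, depending only on $\bar g$, such that $Z=Z_0+ua$ satisfies \eqref{key} on $\{u<u_0\}$, with $\cD$ replaced by $\cD+u$. For small $u_0$ the constants there depend only on $n$. So \eqref{divW} holds on this set with the same replacement, and $Z$ still tends to zero at a smooth boundary.

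Since $\Omega$ is regular, we can choose $\chi_0$ equal to $1$ near $K$, vanishing near the pole, and supported in $K\cup\{u<u_0\}$. As $u_j\le u$, the inequality holds on the support of $\chi_0$ for every $\Omega_j$. The proofs of Proposition \ref{smooth} and Theorem \ref{A} now apply, with $\{|x|\ge2\}$ replaced by the closure of $\{\chi_0<1\}$.
\end{proof}

\section{Explicit computations in dimension three}\label{comp}

We now construct the field $Z$ of Theorem \ref{local} for $n=2$. Here $\sigma=\frac32$ and $\nu=\frac12$, and $Q_1$ is indefinite. Inequality \eqref{sos} reads
\begin{equation}\label{sos2}
\Dv Z_0-a\cdot q\ge\frac\eta6|2T-q|^2+\Big(\frac\eta2+\frac23\Big)|\ty|^2+\frac{\eta-1}{6}\,\ty\cdot\tb+\Big(\frac34-\frac\eta{24}\Big)|\tb|^2 .
\end{equation}
For $\eta\le\frac32$ the right side is at least $c\,\cD$. For $\eta\le\Lambda$ it is at least $c\eta|T|^2-C\Theta$.

For $\eta\ge\frac32$ we use the power $\eta^{1/2}$, which is the Stein--Weiss exponent in dimension three. Put $\kappa=\eta-\frac{3}{4\eta}$, so that $T=P/\eta+\kappa e-b$ by \eqref{P}. Inserting this in Lemma \ref{bochner}, we find that the terms in $|P|^2$ and $|b|^2$ cancel:
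\[
\Dv(\eta^{-1/2}P)\ge\eta^{-1/2}P\cdot\Big(\frac b2-\frac{3y}{4\eta^2}\Big)+\eta^{1/2}\Big(\frac{\kappa^2}{2}+\kappa\beta-\frac32\Big).
\]
By \eqref{first}, the field $Y_*=\eta^{-1/2}P-\frac12\eta^{-3/2}y-\eta^{1/2}b$ therefore satisfies
\[
\Dv Y_*\ge\eta^{1/2}\Big(\frac{\kappa^2}{2}-\frac{\beta}{2\eta}-\frac{3}{8\eta^2}\Big).
\]
Let
\[
Z_*=2\sigma^{-1/2}Y_*-\frac{14}{9}b+\lambda_*a,
\]
with $\lambda_*$ chosen to give the normalization in \eqref{form}. Write $\eta=\frac32s^2$ with $s\ge1$. Using \eqref{aq} and completing the square in $b$, we obtain
\[
\Dv Z_*-a\cdot q\ge\frac34\Big|b-\Big(\frac{5s^2}{9}+\frac{4}{9s}\Big)e\Big|^2+\Psi(s),
\]
where
\[
\Psi(s)=\frac94s^5-\frac{67}{27}s^4-\frac{101}{54}s+\frac73-\frac{4}{27s^2}-\frac{1}{12s^3}.
\]
We have $\Psi(1)=\Psi'(1)=0$, and for $s\ge1$,
\[
\Psi''(s)=45s^3-\frac{268}{9}s^2-\frac{8}{9s^4}-\frac1{s^5}>13 .
\]
The coefficient of $e$ inside the square equals $1$ at $s=1$. Hence
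\begin{equation}\label{star}
\Dv Z_*-a\cdot q\ge c\,\Theta\qquad\text{for }\tfrac32\le\eta\le\Lambda .
\end{equation}

At $\eta=\frac32$, the coefficients of both $Z_0$ and $Z_*$ in \eqref{form} satisfy
\[
f_0=\tfrac43,\qquad \tfrac32f_1+f_2=0,\qquad f_2-\tfrac12f_1=-\tfrac{10}{3},
\]
so they agree. Thus the field $Z_1$ which equals $Z_0$ for $\eta\le\frac32$ and $Z_*$ for $\eta\ge\frac32$ has Lipschitz coefficients, and its divergence has no singular part on $\{\eta=\frac32\}$. Take $Z=(1-\theta)Z_1+\theta Z_0$, with $\theta>0$ small depending on $\Lambda$. Then \eqref{sos2} and \eqref{star} give $\Dv Z\ge a\cdot q+c\,\cD$ for all $\eta\le\Lambda$. This completes the proof of Theorem \ref{local}.

\appendix
\section{Analysis}\label{app}
\renewcommand{\thesubsection}{\thesection.\Roman{subsection}}

\subsection{Thickness}
The argument is the standard one from the theory of removable singularities; see \cite{bp84,lab03}.

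\begin{proof}[Proof of Lemma \ref{thick}]
Let $\mathcal N$ be the Newtonian kernel and $U=\mathcal N*\mu$. For $r\le1$ we have
\[
\big\|r^{1-n}\mu(B(\cdot,r))\big\|_{L^p}^p\le Cr^{-(n+3)+\alpha(p-1)+n+1}=Cr^{2\alpha/\nu-2}.
\]
The exponent is positive, and $U=O(|z|^{1-n})$ at infinity. Summing over dyadic $r$ gives $\|U\|_{L^p}\le C$.

For $t>0$, let $w=tU-\sigma\nu t^p\,\mathcal N*U^p$. On $\Omega$ we have $\Delta w=\sigma\nu(tU)^p\ge\sigma\nu w_+^p$. By the maximum principle $w\le\psi_j$ for every $j$, so $w\le\psi$. Since $U$ is bounded on $B(x,\frac12)$, we get $\psi(x)\ge w(x)\ge ct-Ct^p$. Now choose $t$ small.
\end{proof}

\subsection{Harmonic measure}

\begin{proof}[Proof of Lemma \ref{dirichlet}]
For $f\in C(S^{n+1})$, let $v_j$ solve the Dirichlet problem for $\Delta_g$ on $\Omega_j$ with boundary values $f$. Suppose that $0\le f\le1$ and that $f$ vanishes on $B(x,R)$. Extend $w_j=\psi v_j$ by zero outside $\Omega_j$. Since $w_j\le\psi$, we have
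\[
\Delta w_j\ge Vw_j\ge\sigma\nu w_j^p\qquad\text{in }B(x,R).
\]
So $w_j$ is subharmonic there, and it is bounded by the singular Yamabe solution of the ball. That is, $w_j$ satisfies both inequalities in \eqref{ko}. In particular $v_j(x)\le(2u(x)/R)^\nu$.

For general $f$, it follows that
\[
|v_j(x)-f(x)|\le\operatorname*{osc}_{B(x,R)}f+2\|f\|_\infty\big(2u(x)/R\big)^\nu .
\]
As $u\to0$ at $\partial\Omega$, every subsequential limit of $v_j$ has boundary values $f$. The maximum principle gives uniqueness. The inequalities \eqref{ko} pass to the limit by dominated convergence, and then to Borel sets by approximation.
\end{proof}

The next lemma replaces the usual comparison between the Green's function and harmonic measure. It needs no assumption on the capacity of the complement.

\begin{lemma}\label{pole}
Let $\Omega$ be regular, $x\in\Omega\cap\R^{n+1}$, and let $E\subset\partial\Omega\cap\big(B(x,2r)\setminus B(x,r)\big)$ be a Borel set. Then
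\[
\omega^x(E)\le\frac{C\,\omega(B(x,8r))}{h(x)\,u(x)\,r^{n-1}} .
\]
\end{lemma}

\begin{proof}
Let $f(z)=\psi(z)\omega^z(B(x,8r))$, so that $f_E\le f$. By \eqref{ko} there is $L=Cr^{-\nu}$ such that $\psi-f\le L$ on $\Omega\cap B(x,4r)$ and $f_E\le L$ on $B(x,r/2)$.

Let $\tilde f$ equal $\min\{f,L\}$ on $\Omega$ and $L$ on $K$. Since $\psi\to\infty$ at $\partial\Omega$, we have $\tilde f=L$ near $K\cap B(x,4r)$. Where $f<L$ in $B(x,4r)$, we have $\psi<2L$, and so $V\le Cr^{-2}$. Thus $\tilde f$ is a positive supersolution of $\Delta-Cr^{-2}$ on the whole ball $B(x,4r)$. The weak Harnack inequality \cite[Theorem 8.18]{gt} and \eqref{ko} give
\[
\inf_{B(x,r)}\tilde f\ge cr^{-n-1}\int_{B(x,r/2)}f_E\ge cf_E(x).
\]
On $\Omega\cap\partial B(x,r)$ we have $G_V(x,z)\le Cr^{1-n}$, and hence $f_E(x)G_V(x,z)\le Cr^{1-n}f(z)$. Dividing by $\psi(z)$,
\[
\psi(x)^2\,\omega^x(E)\,G(x,z)\le Cr^{1-n}\,\omega^z(B(x,8r)).
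\]
Both sides are $g$-harmonic in $z$ outside $B(x,r)$, and the left side tends to zero at $\partial\Omega$. By the maximum principle the inequality holds at $z=\infty$. Since $\psi^2G=hu$, this is the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{density}]
Let $F_\tau$ be the set of $\xi\in\partial\Omega$ with $\limsup_{r\to0}r^{-\alpha}\omega(B(\xi,r))\ge\tau$. The density theorem \cite[Theorem 6.9]{mat95} gives $\cH^\alpha(F_\tau)\le C/\tau$. The complement of $F_\tau$ is contained in the increasing union, as $r_0\to0$, of the closed sets
\[
E=\{\xi\in\partial\Omega:\ \omega(B(\xi,r))\le\tau r^\alpha\text{ for all }r\le r_0\}.
\]
So it suffices to show that $\omega(E)\le C\tau^\eps I$.

Let $G(x)=t$, and put $\vartheta=\tau u(x)^{\alpha-n}/h(x)$. Let
\[
R_t=\frac{r_0}{5\max_{G=t}u}.
\]
This tends to infinity as $t\to0$, because $\Omega$ is regular. Take $1\le R\le R_t$. By \eqref{ko}, the part of $E$ outside $B(x,Ru(x))$ has $\omega^x$-measure at most $(2/R)^\nu$.

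Divide the rest into the annuli $B(x,2r_i)\setminus B(x,r_i)$, where $r_i=2^{-i}Ru(x)$ and $i\ge1$. If an annulus meets $E$, then $\omega(B(x,8r_i))\le\tau(10r_i)^\alpha$. Summing the estimate of Lemma \ref{pole} over $i$, we get
\[
\omega^x(E)\le(2/R)^\nu+CR\,\vartheta .
\]
If $\vartheta\le1$, choose $R=\min\{\vartheta^{-1/\sigma},R_t\}$. Since $\eps\le\nu/\sigma$, this gives
\[
\omega^x(E)\le C\vartheta^\eps+CR_t^{-\nu},
\]
and the same bound is trivial if $\vartheta>1$. Finally, $\omega(E)=\int\omega^x(E)\,d\mu_t(x)$. Let $t\to0$.
\end{proof}

\subsection{Curved backgrounds}\label{curved}
We record the changes to section \ref{back} needed for Theorem \ref{E}. The potential $V$ is replaced by $V+\nu J$, and all balls have radius less than a small constant depending on $\bar g$ and $\Omega$. Choose $u_0$ so that $V+\nu J\ge1$ on $\{u\le u_0\}$.

The identity $\Delta_gu^\nu=-(V+\nu J)u^{\nu+2}$ shows that $\min\{u,u_0\}^\nu$ is $g$-superharmonic. So $g$ has a Green's function, and $G(\cdot,z)\le Cu^\nu$ near $\partial\Omega$, uniformly for $z$ in compact sets. The convergence $G_j\to G$ follows from monotonicity as before. It also follows that $G_V(x,z)$ is bounded for $u(x)\le u_0/2$ and $u(z)=u_0$. By the maximum principle, for such $x$ the function $G_V(x,\cdot)$ is bounded on $\{u<u_0\}$ by a constant plus the Green's function of $1-\Delta$ on the closed manifold. Hence $G_V(x,z)\le C\dist(x,z)^{1-n}$ near $\partial\Omega$.

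On a small geodesic ball, a large constant multiple of $\big(R/(R^2-\dist(x,\cdot)^2)\big)^\nu$ is a supersolution of $\Delta w=\sigma\nu w^p+\nu Jw$, and the right side of this equation is increasing in $w$ in the relevant range. So the first inequality in \eqref{ko} holds up to a constant factor. So does the second, by the local maximum principle for subsolutions of $\Delta w\ge-Cw$ \cite[Theorem 9.20]{gt}. These estimates, the weak Harnack inequality and the density theorem are all that the proofs of Lemmas \ref{dirichlet} and \ref{pole} and Proposition \ref{density} use.

\end{document}
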